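\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\setlist[enumerate]{label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Blow-up by collision for gKdV]{Blow-up by collision of two solitons for the mass-critical gKdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the solution of the mass-critical generalized Korteweg-de Vries equation
\[
\partial_t u+\partial_x(\partial_x^2u+u^5)=0
\]
which behaves as $t\to-\infty$ like the sum of two solitons with speeds $c_1<c_2$ and arbitrary signs. We prove that it blows up, in finite or infinite time, whenever $c_2/c_1>\frac32$, and also for all smaller ratios outside a discrete set. The result is not perturbative.

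If the solution stayed bounded, its mass and energy would prevent it from radiating. We compute its exponential tail to all orders before the collision, and we find a term which is incompatible with the absence of radiation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
We study the collision of two solitons for the mass-critical generalized Korteweg-de Vries (gKdV) equation
\begin{equation}\label{gKdV}
\partial_tu+\partial_x(\partial_x^2u+u^5)=0,\qquad (t,x)\in\RR\times\RR .
\end{equation}
By Kenig-Ponce-Vega~\cite{KPV}, the Cauchy problem is locally well-posed in $H^1$, higher Sobolev regularity persists, and $\|\partial_xu(t)\|_{L^2}\to\infty$ at a finite endpoint of the lifespan. The quantities
\[
M(u)=\int u^2\,\dd x,\qquad E(u)=\int\Big(\frac12(\partial_xu)^2-\frac16u^6\Big)\dd x
\]
are conserved. If $u$ is a solution, so are $-u$ and $u(-t,-x)$.

Let $Q(x)=(3\operatorname{sech}^22x)^{1/4}$ and $Q_c(x)=c^{1/4}Q(\sqrt c\,x)$. The solitons $\pm Q_c(x-ct-x_0)$ all have mass $M(Q)=\sqrt3\pi/2$ and zero energy. Given $0<c_1<c_2$, signs $\iota_j=\pm1$ and positions $x_j\in\RR$, the \emph{incoming two-soliton} is the solution such that
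\begin{equation}\label{incoming}
\lim_{t\to-\infty}\Big\|u(t)-\sum_{j=1,2}\iota_jQ_{c_j}(\cdot-c_jt-x_j)\Big\|_{H^1}=0 .
\end{equation}
Its existence and uniqueness are due to Martel~\cite{Martel}; see Remark~\ref{re:signs}. The faster soliton starts on the left and catches up with the slower one. Our result gives the outcome.

\begin{theorem}\label{thm:main}
There is a set $\mathcal Z\subset(1,\frac32]$ of algebraic numbers, with no accumulation point other than possibly $1$, such that the following holds. Let $c_2/c_1\notin\mathcal Z$, and let the signs and positions be arbitrary. Let $T\le\infty$ be the maximal time of existence of the incoming two-soliton $u$. Then
\[
\limsup_{t\uparrow T}\|\partial_xu(t)\|_{L^2}=\infty .
\]
\end{theorem}

\begin{remark}
Two questions are left open. We do not decide whether $T$ is finite. We also do not treat the ratios in $\mathcal Z$, at which two decay rates in our expansion might coincide and produce a cancellation. We know of no ratio for which the conclusion fails.
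\end{remark}

\begin{remark}\label{re:signs}
Theorem~1 of~\cite{Martel} states that, for equal signs, there is exactly one $H^1$ solution satisfying~\eqref{incoming}. Its proof does not use the signs. We need it only to identify $u$ with the solution constructed in Proposition~\ref{prop:tail}, after the change $(t,x)\mapsto(-t,-x)$. For opposite signs, a reader who wishes to rely only on the published statement may take that construction as the definition of the two-soliton.
\end{remark}

\subsection{Blow-up for the critical gKdV equation}
Solutions with mass below $M(Q)$ are bounded in $H^1$~\cite{Wein}. Merle~\cite{Merle} proved blow-up in finite or infinite time for negative energy and mass slightly above $M(Q)$. Finite time blow-up and the description of the flow near one soliton were obtained by Martel-Merle~\cite{MMJAMS} and Martel-Merle-Rapha\"el~\cite{MMR}; see~\cite{MP} for recent developments.

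At larger mass, blow-up solutions have been constructed by prescribing their asymptotic form. Combet-Martel~\cite{CM} built finite time blow-up with several bubbles. Lan-Yuan~\cite{LY1} built a solution made of two bubbles of opposite signs which blows up in infinite time through their strong interaction. They also constructed a strongly interacting three-soliton~\cite{LY2}.

The work~\cite{LY1} is the starting point of this article. It exhibits one trajectory at mass $2M(Q)$ on which the interaction of two bubbles causes blow-up. Theorem~\ref{thm:main} shows that blow-up is the rule for two-solitons. The solution is prescribed only before the collision, and no ansatz is available afterwards.

\subsection{Previous results on collisions}
For the integrable KdV and mKdV equations, solitons survive their collisions unchanged. For the quartic gKdV equation, Martel-Merle described the collision when one soliton is very small~\cite{MMAnn} and when the two are nearly equal~\cite{MMInv}. In both cases it is inelastic, but both solitons survive. Mu\~noz~\cite{Munoz} treated general nonlinearities for small solitons.

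The closest work to ours is Martel-Merle~\cite{MMIMRN}. It proves inelasticity for the quartic equation in an explicit range of speeds, without describing the collision. The idea of reading inelasticity in an exponential tail created by the interaction comes from that paper. The general plan of excluding non-radiative behavior in order to determine the dynamics is familiar from critical wave equations~\cite{DKM,JL}.

\subsection{A roadmap of the proof}
We reverse time. Thus $u$ is a two-soliton as $t\to+\infty$, and we assume for contradiction that it is global and bounded in $H^1$.

In Section~\ref{S:exp} we expand $u$ to all orders in exponentials as $t\to+\infty$. Expansions of this kind were used for one soliton by Duyckaerts-Merle~\cite{DM}. The tail of each soliton scatters on the other and creates Airy waves $e^{-\kappa x+\kappa^3t}$, which bounce between the two. We show that a wave with $\re\kappa>0$ and $\re\kappa^3<0$ appears to the right of both solitons. Its envelope travels to the left, and we call it \emph{receding}. The required scattering coefficients do not vanish because, for the quintic power, the monodromy of the linearized equation at a complex pole is a reflection up to sign. This is the structure of hypergeometric equations~\cite{BH}. Complex poles were used to exclude breathers in~\cite{Denzler}.

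In Section~\ref{S:norad} we show that a bounded solution with mass $2M(Q)$ and zero energy does not radiate. We use the mass as a space variable, so that the energy becomes quadratic, and we average Kato's identity~\cite{Kato} in time.

In Section~\ref{S:rigid} we show that the absence of radiation excludes receding waves. We continue the Fourier transform of the tail analytically, controlling high frequencies from the past and low frequencies from the future. Related two-time arguments appear in unique continuation~\cite{EKPV}. For the known spatial decay of multi-solitons, see~\cite{CF}.

\subsection{Notation and conventions}
We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. We write $t_\pm=\max(\pm t,0)$ and
\begin{gather*}
k_j=\sqrt{c_j},\qquad \Delta=c_2-c_1,\qquad L=c_2+1,\\
y_j=x-c_jt-x_j,\qquad R_j=\iota_jQ_{c_j}(y_j),\qquad
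\Psi(U)=\partial_tU+\partial_x(\partial_x^2U+U^5).
\end{gather*}
Set $\mathcal L=-\partial_y^2+1-5Q^4$ and $\mathcal H=-\partial_y\mathcal L$. We denote by $\mathcal H_j$ the corresponding operator for $Q_{c_j}$. Recall that $\mathcal LQ'=0$, and that $\mathcal L\ge0$ on $Q^\perp$ because $Q$ minimizes $E$ at its mass~\cite{Wein}.

Let $\mathcal A$ be the algebra of smooth complex functions on $\RR$ which have, at each of $\pm\infty$, an asymptotic expansion $\sum p_\kappa(y)e^{-\kappa y}$ that can be differentiated termwise. Here the $p_\kappa$ are polynomials, and only finitely many terms exceed any given exponential. We call these $\kappa$ the exponents of the function.

\section{Asymptotic expansion of the two-soliton}\label{S:exp}

\subsection{The linearized operator}
The characteristic equation of $\mathcal HA=\lambda A$ at infinity, for $A=e^{-\kappa y}$, is $\kappa(1-\kappa^2)=\lambda$. Set $\lambda_*=2/(3\sqrt3)$.

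\begin{lemma}\label{le:H}
Let $\re\lambda>0$.
\begin{enumerate}
\item Two roots have positive real part, and the third is $-\gamma$ with $\re\gamma>1$. The roots are distinct unless $\lambda=\lambda_*$. No two of them differ by a real number of modulus at least $2$.
\item The only polynomially bounded solution of $\mathcal HA=\lambda A$ is $0$.
\item If $F\in\mathcal A$ is polynomially bounded, then $(\mathcal H-\lambda)A=F$ has a unique polynomially bounded solution, and $A\in\mathcal A$. Each exponent of $A$ at $\pm\infty$ has the form $\kappa\pm4n$, $n\ge0$, where $\kappa$ is an exponent of $F$ at $\pm\infty$ or a root with $\pm\re\kappa>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). If $\re\kappa\in\{0,-1\}$, then $\re(\kappa-\kappa^3)\le0$. The location of the roots follows by continuity from small $\lambda>0$. The three roots satisfy $(\kappa-\kappa')^2=4-3\kappa''^2$, and $\kappa''$ is not imaginary.

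Proof of (ii). By (i), such a solution decays exponentially. Pairing with $Q$ gives $A\perp Q$. Pairing with $\overline{\mathcal LA}$ and taking real parts gives $\int A\,\overline{\mathcal LA}=0$. Since $\mathcal L\ge0$ on $Q^\perp$, we get $\mathcal LA\in\mathbb CQ$. Hence $A\in\mathbb CQ'$, so $\mathcal LA=0$ and $A=0$.

Proof of (iii). The solutions decaying at $+\infty$ form a plane, and those decaying at $-\infty$ form a line. These spaces are complementary by (ii). Thus there is an exponentially decaying Green function, which gives $A$.

Near $+\infty$, the potential is a power series in $e^{-4y}$, and the equation can be solved formally by recursion. A long truncation leaves an error $O(e^{-Ky})$ with $K$ arbitrarily large. It is removed by a correction of the same size, obtained by integrating from $+\infty$. The resulting solution differs from $A$ by a decaying homogeneous solution, which has a Frobenius expansion. The argument at $-\infty$ is the same.
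\end{proof}

Let $\lambda\ne\lambda_*$. By (i), for each root $\kappa$ there are solutions
\[
A^\pm_\kappa(y)=e^{-\kappa y}f^\pm_\kappa(e^{\mp4y})\qquad(\pm y>0),
\]
where $f^\pm_\kappa$ is holomorphic in the unit disc and $f_\kappa^\pm(0)=1$. Every solution has three \emph{right amplitudes} in the basis $(A^+_\kappa)$ and three \emph{left amplitudes} in the basis $(A^-_\kappa)$. By (i), these are the coefficients of $e^{-\kappa y}$ in its two expansions.

\begin{lemma}\label{le:four}
Let $\re\lambda>0$ and $\lambda\ne\lambda_*$. At least four of the six amplitudes of a nonzero solution of $\mathcal HA=\lambda A$ are nonzero.
\end{lemma}

\begin{proof}
Write $A^+_\kappa=\sum_{\kappa'}S_{\kappa\kappa'}A^-_{\kappa'}$. It suffices to prove that no minor of $S$ vanishes. Indeed, if exactly $r\ge1$ right amplitudes are nonzero, then at most $r-1$ left amplitudes can vanish.

\textbf{Step 1.} Behavior at the pole. Solutions extend holomorphically to $|\im y|<\pi/4$. Put $y=\tau\pm i\pi/4$. We have $A=z'$ with $z=-\lambda^{-1}\mathcal LA$, and in both cases
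\begin{equation}\label{pole}
z'''-z'-\frac{15}{\sinh^22\tau}\,z'=\lambda z .
\end{equation}
The indices at $\tau=0$ are $0$, $-\frac12$ and $\frac72$. A logarithm could arise only at the step $n=4$ of the recursion for $\tau^{-1/2}\sum a_n\tau^n$. In this recursion, $\lambda$ enters step $n$ through $\lambda a_{n-3}$, and $a_1=0$. So the compatibility condition at $n=4$ is the same as for $\lambda=0$. It holds there, because $(\sinh2\tau)^{-1/2}$ is a solution.

Thus~\eqref{pole} has a basis made of one holomorphic solution and two solutions of the form $\tau^{-1/2}\times$(holomorphic). Continue a solution from $\tau>0$ to $\tau<0$ on either side of $0$, and take the mean of the two results. This mean is a multiple of the holomorphic solution.

\textbf{Step 2.} Structure of $S$. Set $\tilde A^\pm_\kappa(\tau)=e^{-\kappa\tau}f^\pm_\kappa(-e^{\mp4\tau})$ for $\pm\tau>0$. For $\epsilon=\pm1$, the function $e^{\epsilon i\pi\kappa/4}A^+_\kappa(\tau+\epsilon i\pi/4)$ equals $\tilde A_\kappa^+$ for $\tau>0$. It continues through $\epsilon\im\tau<0$ to
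\[
\sum_{\kappa'}S_{\kappa\kappa'}e^{\epsilon i\pi(\kappa-\kappa')/4}\tilde A^-_{\kappa'}\qquad(\tau<0).
\]
By Step 1, the matrix $S_{\kappa\kappa'}\cos\frac\pi4(\kappa-\kappa')$ has rank at most one. By Lemma~\ref{le:H}(i), the cosines are nonzero and the numbers $\zeta_\kappa=e^{i\pi\kappa/2}$ are distinct. Hence
\[
S_{\kappa\kappa'}=\frac{p_\kappa\,q_{\kappa'}}{\zeta_\kappa+\zeta_{\kappa'}}
\]
for some $p_\kappa,q_{\kappa'}$. These are all nonzero since $S$ is invertible. Cauchy's determinant formula concludes the proof.
\end{proof}

By scaling, both lemmas apply to $\mathcal H_j$. The characteristic equation becomes $\kappa(c_j-\kappa^2)=\lambda$, and the double root occurs at $\lambda=k_j^3\lambda_*$.

\subsection{The formal solution}
A \emph{term of type} $(\kappa,\mu)\in\mathbb C^2$ is a function $p(t,x)e^{-\kappa x-\mu t}$, where $p\neq0$ is a polynomial. Its \emph{$c$-rate} is $\mu+c\kappa$. If $\mu=-\kappa^3$, we call the term a \emph{mode} $\kappa$. For every other type, $\partial_t+\partial_x^3$ acts bijectively on the terms of that type.

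The possible rates at the two solitons form the sets $\Sigma_1,\Sigma_2$ generated by the following rules.
\begin{enumerate}[label=(\alph*)]
\item $k_2\Delta\in\Sigma_1$ and $k_1\Delta\in\Sigma_2$.
\item Each $\Sigma_j$ is closed under addition.
\item If $\lambda\in\Sigma_1$, $\kappa(c_1-\kappa^2)=\lambda$ and $\re\kappa>0$, then $\lambda+\kappa\Delta\in\Sigma_2$.
\item If $\lambda\in\Sigma_2$, $\gamma(\gamma^2-c_2)=\lambda$ and $\re\gamma>0$, then $\lambda+\gamma\Delta\in\Sigma_1$.
\end{enumerate}
A \emph{history} of $\lambda\in\Sigma_j$ is a finite tree of applications of these rules which produces it. Its \emph{weight} is the number of uses of (a) and (d). Each of these uses contributes at least $k_1\Delta$ to $\re\lambda$, and each use of (c) contributes a positive amount. There are finitely many histories of a given weight. Therefore each $\Sigma_j$ has finitely many elements in any half-plane $\re\lambda\le K$.

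Consider formal sums
\[
F_j=\sum_{\lambda\in\Sigma_j\cup\{0\}}e^{-\lambda t}F_{j,\lambda}(t,y_j),\qquad F_{j,\lambda}\in\mathcal A[t].
\]
Expanding the coefficients as $y_j\to\pm\infty$ gives formal sums of terms $F_j^\pm$. We say that the pair $F=(F_1,F_2)$ is \emph{matched} if $F_1^+=F_2^-$, all terms of $F_1^-$ have $\re\kappa<0$, and all terms of $F_2^+$ have $\re\kappa>0$. Matched pairs form an algebra stable under $\partial_t$ and $\partial_x$. The \emph{order} of $F$ is the least $\re\lambda$ such that some $F_{j,\lambda}$ is nonzero.

\begin{proposition}\label{prop:formal}
There is a real matched pair $U$ with $U_{j,0}=R_j$ and $\Psi(U)=0$.
\end{proposition}

\begin{proof}
For finite sums $B_1,B_2$ as above and a finite sum of terms $G$, set
\begin{gather*}
[B_1]=\big(B_1,(1-\chi(y_2))B_1^+\big),\qquad [B_2]=\big(\chi(y_1)B_2^-,B_2\big),\\
[G]=\big(\chi(y_1)G,(1-\chi(y_2))G\big).
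\end{gather*}
These pairs are matched provided that $B_1$ decays on the left, $B_2$ decays on the right, and all terms of $B_1^+,B_2^-,G$ have their $c_j$-rates in $\Sigma_j\cup\{0\}$. We start from $U=[R_1]+[R_2]$, which is matched by (a) and (b). Then $\Psi(U)$ has positive order.

Suppose that $F=\Psi(U)$ has order $K>0$, and let $\re\lambda=K$. The terms of $e^{-\lambda t}F_{1,\lambda}$ at $+\infty$ belong to $F_2^-$. So their $c_2$-rates $\lambda+\kappa\Delta$ have real part at least $K$, that is, $\re\kappa\ge0$. Thus $F_{1,\lambda}$ is polynomially bounded, and so is $F_{2,\lambda}$ by the same argument. Using Lemma~\ref{le:H}(iii) and descending induction on the degree in $t$, we solve
\[
(\partial_t-\lambda+\mathcal H_j)B_{j,\lambda}=-F_{j,\lambda},\qquad\text{and set}\quad B_j=\sum_{\re\lambda=K}e^{-\lambda t}B_{j,\lambda}.
\]
By that lemma and rules (a)--(d), the pairs $[B_j]$ are matched.

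The terms of $B_1^+$ and $B_2^-$ with $\re\kappa=0$ are not modes. They are obtained by inverting $\partial_t+\partial_x^3$ on the corresponding terms of $-F_1^+=-F_2^-$. Hence they have the same sum $G$ in $B_1^+$ and in $B_2^-$. It follows that $B=[B_1]+[B_2]-[G]$ has order $K$, with leading part $(B_1,B_2)$. Therefore $\Psi(U+B)$ has order larger than $K$.

The orders tend to infinity under iteration, so the process converges formally. Each step commutes with complex conjugation.
\end{proof}

\subsection{The tail of the two-soliton}
We call $\mathcal T=U_2^+$ the \emph{tail}. It is a formal solution of~\eqref{gKdV}. Its terms satisfy $\re\kappa>0$ and $\re(\mu+c_2\kappa)\ge0$. Let $\mathcal T^K$ be the finite sum of its terms with $\re(\mu+L\kappa)<K$.

\begin{proposition}\label{prop:tail}
There is a solution $u\in C([T_0,\infty);H^3)$ of~\eqref{gKdV} with $u-R_1-R_2\to0$ in $H^1$ as $t\to+\infty$, such that for all $K'<K$,
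\begin{equation}\label{est:tail}
\|u(t)-\mathcal T^K(t)\|_{H^2(x>Lt-1)}\lesssim e^{-K't}.
\end{equation}
Moreover, for some $\epsilon_0>0$,
\begin{equation}\label{est:future}
\|u(t)\|_{H^2(x>Lt-1)}\lesssim e^{-\epsilon_0t},\qquad\int_{x>0}x\,u^2(t)\,\dd x<\infty .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Approximate solution. Let $U_j^K$ be the part of $U_j$ with $\re\lambda<K$. With $\bar c=\frac12(c_1+c_2)$, set
\[
U^K=(1-\chi(x-\bar ct))U_1^K+\chi(x-\bar ct)U_2^K.
\]
Both rates of each term of $U_1^+=U_2^-$ have nonnegative real part. Hence $e^{-\lambda t}U_{1,\lambda}$ is $O(t^Ce^{-t\re\lambda/2})$ in $H^5(x<\bar ct)$. The same holds for $e^{-\lambda t}U_{2,\lambda}$ in $H^5(x>\bar ct-1)$.

Now $\Psi(U_j^K)$ is a finite sum of derivatives of products whose total rate has real part at least $K$. Also, near $x=\bar ct$, both $U_1^K$ and $U_2^K$ agree, up to $O(e^{-Kt/3})$, with the sum of the terms of $U_1^+$ whose $\bar c$-rate has real part less than $K/2$. Therefore
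\[
\|\Psi(U^K)\|_{H^4}\lesssim e^{-Kt/3},\qquad\|U^K-R_1-R_2\|_{H^5}\to0 .
\]

\textbf{Step 2.} Exact solution. Let $u_n$ be the solution with $u_n(n)=U^K(n)$, and let $w=u_n-U^K$. As long as $\|w\|_{H^4}\le1$, the standard energy estimate gives
\[
\Big|\frac{\dd}{\dd t}\|w\|_{H^4}\Big|\le C_0\|w\|_{H^4}+\|\Psi(U^K)\|_{H^4}
\]
for large $t$, with $C_0$ independent of $K$. For $K$ large, Gronwall's lemma yields $\|w\|_{H^4}\lesssim e^{-Kt/3}$ uniformly in $n$. The $L^2$ version of the estimate shows that $(u_n)$ converges to a solution $u$. It also shows that $u$ is the same for all large $K$. Expanding $U_2^K$ on $x>Lt-1$ gives~\eqref{est:tail}.

The first part of~\eqref{est:future} is~\eqref{est:tail} for small $K$. For the second part, let $\psi_n$ be bounded smooth weights which vanish on $(-\infty,0]$, have uniformly bounded derivatives, and increase to a linearly growing weight. Then $|\frac{\dd}{\dd t}\int\psi_n(x-Lt)u^2|\lesssim e^{-2\epsilon_0t}$ uniformly in $n$. We integrate from $t=+\infty$ and let $n\to\infty$.
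\end{proof}

\subsection{Existence of a receding mode}

\begin{proposition}\label{prop:mode}
There is a set $\mathcal Z$ as in Theorem~\ref{thm:main} such that, if $c_2/c_1\notin\mathcal Z$, then $\mathcal T$ contains a mode $\kappa$ with $\re\kappa^3<0$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Chains. A \emph{chain} is a history that starts from $\lambda_0=k_2\Delta\in\Sigma_1$ and applies (c) and (d) alternately:
\[
\lambda_n'=\lambda_n+\kappa_n\Delta\in\Sigma_2,\qquad\lambda_{n+1}=\lambda_n'+\gamma_n\Delta\in\Sigma_1 .
\]
Suppose that the chain is the only history of $\lambda_n'$, and that none of its rates gives a double root. We claim that $\mathcal T$ contains the mode $\kappa_n$.

Each rate $\lambda\in\Sigma_j$ of the chain has only one history, so it is not a sum. Thus $(\partial_t-\lambda+\mathcal H_j)U_{j,\lambda}=0$. If $U_{j,\lambda}\ne0$, its leading coefficient in $t$ is a nonzero solution of $\mathcal H_jA=\lambda A$.

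For $\lambda=\lambda_i$, two left amplitudes of $A$ vanish, because $U_1$ decays on the left. By Lemma~\ref{le:four}, the mode $\kappa_i$ occurs in $U_1^+=U_2^-$. Hence $U_{2,\lambda_i'}\ne0$.

For $\lambda=\lambda_i'$, one right amplitude vanishes, because $U_2$ decays on the right. The left amplitude of the root $\kappa'\ne\kappa_i$ with $\re\kappa'>0$ also vanishes. Otherwise $\lambda_i'-\kappa'\Delta$ would belong to $\Sigma_1\cup\{0\}$, and $\lambda_i'$ would have a second history. By Lemma~\ref{le:four}, the mode $\kappa_i$ occurs in $\mathcal T$ and the mode $-\gamma_i$ occurs in $U_2^-=U_1^+$. Hence $U_{1,\lambda_{i+1}}\ne0$.

Finally, $U_{1,\lambda_0}\neq0$ because of the left tail of $R_2$. The claim follows by induction.

\textbf{Step 2.} The case $c_2>\frac32c_1$. Take
\[
\kappa_0=\tfrac12\big(k_2+i\sqrt{3c_2-4c_1}\big),\qquad\text{so that}\quad\re\kappa_0^3=\tfrac12k_2(3c_1-2c_2)<0 .
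\]
The rate $\lambda_0'$ is not real and has real part $\frac32k_2\Delta$. Any history of it uses (c). An innermost use of (c) is applied to a real $\lambda\ge\lambda_0$, with equality only if $\lambda$ is given directly by (a). For such $\lambda$, the two roots with positive real part are conjugate, with real part at least $k_2/2$. So this use of (c) already gives real part at least $\frac32k_2\Delta$. Hence $\lambda=\lambda_0$ and no other rule is applied. Step 1 gives the result.

\textbf{Step 3.} Histories for nearly equal speeds. Normalize $c_1=1$. As $\Delta\to0$, a fixed history has value $m\Delta+d\Delta^2+O(\Delta^3)$. Rule (a) gives $(m,d)=(1,\frac12)$ in $\Sigma_1$ and $(1,0)$ in $\Sigma_2$. Rule (b) adds the pairs. The other rules send $(m,d)$ to
\[
\begin{array}{ll}
(m,\,d+m)&\text{for (c) with the root near }0,\\
(m+1,\,d-\frac m2)&\text{for (c) with the root near }1,\\
(m+1,\,d+\frac{m+1}2)&\text{for (d).}
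\end{array}
\]
By induction, $d\le\frac14(3m^2-m)$ in $\Sigma_1$ and $d\le\frac14(3m^2+3m)$ in $\Sigma_2$. Both bounds are strictly superadditive in $m$. So equality holds only along the chain which always selects the root near $0$. As a function of $k_2$ near $1$, the value of this chain differs from that of every other history.

\textbf{Step 4.} Conclusion. Fix $k_*>1$ and let $k_2\in[k_*,\sqrt{3/2}]$. Every chain satisfies
\[
\re\lambda_n\ge n\Delta,\qquad|\lambda_{n+1}|\le|\lambda_n|+C(1+|\lambda_n|^{1/3}).
\]
Hence $|\lambda_n|\lesssim n^{3/2}$ and $|\kappa_n|\lesssim n^{1/2}$ for $n\ge1$. Since $\kappa_n^3=\kappa_n-\lambda_n$, we can fix $n$ such that $\re\kappa_n^3<0$ for all chains and all these $k_2$. Only histories of weight at most some $n_1=n_1(k_*)$ can have the value $\lambda_n'$.

The values of these finitely many histories are algebraic functions of $k_2$ over $\mathbb Q$. Continue them from $k_2$ near $1$ along the real axis, passing just above the finitely many branch points. The signs of the real parts of all roots are preserved. Hence, at each real $k_2$ other than a branch point, we recover the values of all these histories, and a chain is continued to a chain.

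Consider the continuation of the chain from Step 3. It is not identically equal to any other history. None of its rates is identically $k_j^3\lambda_*$, since they tend to $0$ as $k_2\to1$. So the assumptions of Step 1 hold outside a finite set of algebraic values of $k_2\in[k_*,\sqrt{3/2}]$.

Let $\mathcal Z$ be the set of ratios for which no chain with $\re\kappa_n^3<0$ satisfies these assumptions. It has the stated properties.
\end{proof}

\section{Bounded solutions at the two-bubble level}\label{S:norad}

In this section, $v\in C([0,\infty);H^3)$ is a solution of~\eqref{gKdV} such that
\begin{equation}\label{hyp}
M(v)=2M(Q),\qquad E(v)=0,\qquad\sup_{t\ge0}\|v(t)\|_{H^1}<\infty .
\end{equation}
With $e=\frac12v_x^2-\frac16v^6$, the local conservation laws are $\partial_tv^2+\partial_xJ_0=0$ and $\partial_te+\partial_xJ_1=0$, where
\begin{equation}\label{flux}
\begin{aligned}
J_0&=(v^2)_{xx}-3v_x^2+\tfrac53v^6,\\
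J_1&=\big(\tfrac12v_x^2+\tfrac16v^6\big)_{xx}-\tfrac32v_{xx}^2-2v^5v_{xx}-\tfrac12v^{10}.
\end{aligned}
\end{equation}

\subsection{A differential inequality}

\begin{lemma}\label{le:ode}
Let $0<\ell\le2\pi$, let $r\in H^1_0(0,\ell)$ be positive on $(0,\ell)$, and set $P=r^2$. Let $W\ge r'^2$ be a finite measure on $(0,\ell)$ such that
\begin{equation}\label{eq:ode}
\tfrac23P''-W+\tfrac53P=c
\end{equation}
for a constant $c$. Then $\int(W-P)\ge0$. Equality holds only if $\ell=\pi$, $W=r'^2$ and $r=a\sin\theta$ for some $a>0$.
\end{lemma}

\begin{proof}
For $\ell\le\pi$ this is the Poincar\'e inequality. Let $h=\ell/2\in(\frac\pi2,\pi]$, and suppose that $\int(W-P)\le0$.

The function $P'$ has bounded variation, and $P=o(\theta)$ as $\theta\to0$. So $P'$ vanishes at $0$, and likewise at $\ell$. Integrating~\eqref{eq:ode} gives $c\ell\ge\frac23\int P>0$. In particular, $P$ is convex near the endpoints.

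\textbf{Step 1.} A multiplier. Let $\phi$ solve
\[
\phi''+\tfrac32\cot\theta\,\phi'+\phi=0\ \text{ on }(0,h),\qquad\phi(h)=-1,\qquad\phi'(h)=0 .
\]
If $h=\pi$, we take the solution which is regular at $\pi$. Near $0$ we have $\phi=\theta^{-1/2}f_1+f_2$, with $f_1,f_2$ even and analytic.

The function $\psi=-\phi'$ is positive just to the left of $h$ and satisfies
\[
\psi''+\tfrac32\cot\theta\,\psi'=\Big(\frac3{2\sin^2\theta}-1\Big)\psi .
\]
It has no positive local maximum, so it is positive on $(0,h)$. Hence $g=1+\phi>0$ on $(0,h)$. Moreover, $(\phi'\sin^2\theta-\frac12\phi\sin\theta\cos\theta)'=-\frac12\phi$, which gives
\begin{equation}\label{mean}
\int_0^h\phi=-\sin h\cos h\ge0 .
\end{equation}
In particular, $\phi>0$ near $0$. We extend $\phi$ evenly about $h$ to a $C^2$ function on $(0,\ell)$.

\textbf{Step 2.} The inequality. With $q=1+\frac53\phi+\frac23\phi''$, the equation for $\phi$ gives
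\[
gr'^2-qP=g(r'-r\cot\theta)^2+(gP\cot\theta)'\quad\text{on }(0,h).
\]
Also $g\cot\theta\to0$ at $h$. Multiply~\eqref{eq:ode} by $\phi$, integrate over $(\epsilon,\ell-\epsilon)$, and use $gW\ge gr'^2$. We obtain
\[
\int_\epsilon^{\ell-\epsilon}(W-P)\ge c\int_\epsilon^{\ell-\epsilon}\phi+\mathcal B_\epsilon(r)+\mathcal B_\epsilon(r(\ell-\cdot)),
\]
where
\[
\mathcal B_\epsilon(r)=\int_\epsilon^hg(r'-r\cot\theta)^2+\Big(\tfrac23\phi P'-\tfrac23\phi'P-gP\cot\theta\Big)(\epsilon).
\]
By the expansion of $\phi$, the last bracket equals $\frac23\phi(\epsilon)\big(P'(\epsilon)-P(\epsilon)/\epsilon\big)+O(P(\epsilon)/\epsilon)$. By convexity, its lower limit is nonnegative.

Letting $\epsilon\to0$, we find $\int\phi=0$ and $r'=r\cot\theta$ on $(0,h)$. By~\eqref{mean}, $h=\pi$. Then $r(\pi)=0$, which is a contradiction.
\end{proof}

\subsection{Absence of radiation}

\begin{proposition}\label{prop:norad}
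Assume~\eqref{hyp}. For every $\eta>0$,
\[
\lim_{t\to\infty}\|v(t)\|_{L^2(x<-\eta t)}=0,\qquad\liminf_{t\to\infty}\|v_x(t)\|_{L^2(x<-\eta t)}=0 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} Mass variable. Set
\[
\theta(t,x)=\frac2{\sqrt3}\int_{-\infty}^xv^2\in[0,2\pi],\qquad\rho(t,\theta(t,x))=v^2(t,x).
\]
Then $\rho(t)$ is bounded in $H^1_0(0,2\pi)$, and for bounded $\phi$,
\[
\int\phi\rho_\theta^2\,\dd\theta=2\sqrt3\int\phi(\theta)v_x^2\,\dd x,\qquad\int\phi\rho^2\,\dd\theta=\frac2{\sqrt3}\int\phi(\theta)v^6\,\dd x .
\]
Thus $E(v)=0$ reads $\int(\rho_\theta^2-\rho^2)\,\dd\theta=0$. For $\phi\in C_c^\infty(0,2\pi)$, let $Y_\phi(t)=\int x\,\phi(\theta)\,\theta_x\,\dd x$. By~\eqref{flux},
\begin{equation}\label{dY}
Y_\phi'=\frac2{\sqrt3}\int\phi(\theta)J_0\,\dd x=\int\Big(\tfrac23\phi''\rho^2-\phi\rho_\theta^2+\tfrac53\phi\rho^2\Big)\dd\theta .
\end{equation}

\textbf{Step 2.} Large time limit. Let $T_n\to\infty$ and $\tau\in[0,1]$. Along a subsequence, $\rho^2(T_n\tau,\theta)$ converges weakly-$*$ in $L^\infty_\tau H^1_0$ to some $P_\tau$. Also $\rho_\theta^2(T_n\tau,\theta)\,\dd\theta\,\dd\tau$ converges to $W_\tau\,\dd\tau$, where $W_\tau$ is a measure on $[0,2\pi]$. By~\eqref{dY}, uniformly in $\tau$,
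\begin{equation}\label{limY}
\frac{Y_\phi(T_n\tau)}{T_n}\to\int_0^\tau\langle c_s,\phi\rangle\,\dd s,\qquad\text{where}\quad c_\tau=\tfrac23P_\tau''-W_\tau+\tfrac53P_\tau .
\end{equation}
For a.e.\ $\tau$ we have $\int(W_\tau-P_\tau)=0$. We also have $W_\tau\ge bP_\tau'-b^2P_\tau$ for all rational $b$, since this holds before the limit. Hence $r=\sqrt{P_\tau}$ belongs to $H^1_0$, and $W_\tau\ge r'^2$.

We claim that, for a.e.\ $\tau$, the distribution $c_\tau$ is locally constant on $\{P_\tau>0\}$. Let $I$ be an interval and $0\le\Phi\in C_c^\infty(I)$. Since $-Y_{\Phi'}=\int\Phi(\theta)\,\dd x$, the Lipschitz function
\[
D(\tau)=-\int_0^\tau\langle c_s,\Phi'\rangle\,\dd s=\lim_{n\to\infty}\frac1{T_n}\int\Phi(\theta(T_n\tau,x))\,\dd x
\]
is nonnegative. Its derivative vanishes a.e.\ on $\{D=0\}$.

If $D(\tau)>0$, then $\min_{\bar I}\rho(T_n\tau)\to0$, because $\int\Phi(\theta)v^2\,\dd x$ is bounded. The $H^1$ bound on $\rho$ then gives $P_\tau\le C|I|$ on $I$, for a.e.\ such $\tau$. So, for a.e.\ $\tau$, either $P_\tau\le C|I|$ on $I$ or $\langle c_\tau,\Phi'\rangle=0$. The claim follows by using rational intervals and countable dense families of $\Phi$.

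\textbf{Step 3.} Conclusion. Apply Lemma~\ref{le:ode} on each component of $\{P_\tau>0\}$. Since $\int(W_\tau-P_\tau)=0$, equality holds on each of them, and $W_\tau$ does not charge $\{P_\tau=0\}$. Thus $W_\tau=r'^2$, and $r$ is a sine arch $a\sin(\theta-\theta_0)$ on each component. It follows that $c_\tau=a^2/3$ on such a component and $c_\tau=0$ elsewhere. In particular, $c_\tau\ge0$.

Fix $\tau\in(0,1]$. If $\theta(T_n\tau,-\eta T_n\tau)\ge\epsilon>0$ along a subsequence, then $Y_\phi(T_n\tau)\le-\eta T_n\tau\int\phi$ for all $0\le\phi\in C_c^\infty(0,\epsilon)$. This contradicts~\eqref{limY}. Hence $\theta(T_n\tau,-\eta T_n\tau)\to0$. Taking $\tau=1$ gives the first assertion.

For every $\epsilon>0$, it also follows that
\[
\limsup_{n\to\infty}\int_0^1\|v_x(T_n\tau)\|^2_{L^2(x<-\eta T_n\tau)}\,\dd\tau\lesssim\int_0^1W_\tau([0,\epsilon])\,\dd\tau .
\]
The right-hand side tends to $0$ with $\epsilon$, since $W_\tau$ has no atom. This gives the second assertion.
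\end{proof}

\subsection{A rate of decay}

\begin{proposition}\label{prop:rate}
Assume~\eqref{hyp} and $\int_{x<0}|x|v^2(0)<\infty$. For every $\eta>0$ and $t\ge1$,
\[
\|v(t)\|_{H^1(x<-\eta t)}\lesssim_\eta t^{-1/2}.
\]
\end{proposition}

\begin{proof}
Set $\sigma=-x/t$. Let $F$ vanish for $\sigma\le\eta$ and satisfy $F''=\chi_1^2$, where $0\le\chi_1\in C_c^\infty(\eta,2\eta)$ is not identically zero. Define
\[
N(t)=t\int F(\sigma)v^2\,\dd x,\qquad\mathcal J(t)=\int\big((F-\sigma F')v^2+6F'e\big)\dd x .
\]
The first moment remains finite by~\eqref{flux} and~\eqref{hyp}, so $N$ is finite. Let $Z=3v_{xx}+\sigma v$. Using~\eqref{flux} and integrating by parts, we compute
\begin{align}
N'&=\mathcal J-\tfrac23\int F'v^6+O(t^{-2}),\label{dN}\\
t\mathcal J'&=\int\chi_1^2\Big(Z^2+4v^5Z+3v^{10}-\tfrac43\sigma v^6\Big)+O(t^{-2})\notag\\
&\ge\tfrac12\|\chi_1Z\|_{L^2}^2-C\int\chi_1^2v^6-Ct^{-2}.\notag
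\end{align}
The function $f=3v_x^2+\sigma v^2$ satisfies $f_x=2v_xZ-v^2/t$. Therefore
\[
\eta\|\chi_1v^2\|_{L^\infty}\le\|(\chi_1f)_x\|_{L^1}\lesssim\|\chi_1Z\|_{L^2}+t^{-1}.
\]
It follows that
\[
\int\chi_1^2v^6\lesssim\|v\|^2_{L^2(\sigma>\eta)}\big(\|\chi_1Z\|_{L^2}^2+t^{-2}\big).
\]
By Proposition~\ref{prop:norad}, the first factor tends to $0$. So $\mathcal J'\ge-Ct^{-3}$ for large $t$. By the same proposition, $\mathcal J\to0$ along a sequence. Hence $\mathcal J\le Ct^{-2}$, and $N$ is bounded by~\eqref{dN}.

Since $\eta$ is arbitrary, this proves the $L^2$ estimate. The bound $\mathcal J\le Ct^{-2}$ then gives $\int F'v_x^2\lesssim t^{-1}$, which proves the estimate for $v_x$.
\end{proof}

\section{Rigidity and end of the proof}\label{S:rigid}

Let $u$ be the solution of Proposition~\ref{prop:tail}. In this section we assume that $u$ is defined on $\RR$ and bounded in $H^1$. It has mass $2M(Q)$ and zero energy. Fix $\eta\in(0,1]$. Proposition~\ref{prop:rate}, applied to $u(-t,-x)$, and~\eqref{est:future} give
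\begin{equation}\label{est:ext}
\|u(t)\|_{H^1(x>\eta t_-+Lt_+)}\lesssim(1+|t|)^{-1/2}\qquad(t\in\RR).
\end{equation}
Constants may depend on $\eta$ and $u$.

\subsection{Exponential decay}
For $\delta\in[0,1]$ and $R\ge0$, set
\[
X_{\delta,R}(t)=R+(\eta+\delta)t_-+Lt_+,\qquad m(\delta,R)=\sup_{t\in\RR}\|u(t)\|_{L^2(x>X_{\delta,R}(t))}.
\]

\begin{proposition}\label{prop:exp}
There is $a>0$ such that $m(\eta,R)\lesssim e^{-aR}$.
\end{proposition}

\begin{proof}
Let $\varrho=\frac54$. We first prove that, if $0<\varrho\delta\le1$ and $\delta R$ is large,
\begin{equation}\label{iter}
m(\varrho\delta,\varrho R)\le C\,m(\delta,R)^2+C\frac R\delta e^{-c\delta R}.
\end{equation}

\textbf{Step 1.} Frequency decomposition. Let $\sigma_1=\eta+\frac{13}{12}\delta$, $\sigma_2=\eta+\frac{14}{12}\delta$ and $\xi_i=\sqrt{\sigma_i/3}$, so that $\xi_2-\xi_1\sim\delta$. For $n\ge2$, let $\nu$ be the probability density on $[\xi_1,\xi_2]$ proportional to $(\zeta-\xi_1)^n(\xi_2-\zeta)^n$. Let $\Pi$ be the Fourier multiplier with symbol
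\[
\int\mathbf 1_{|\xi|<\zeta}\,\nu(\zeta)\,\dd\zeta .
\]
This is a cutoff of Ehrenpreis type. Let $\mathcal U(\tau)=e^{-\tau\partial_x^3}$.

For $\tau>0$, let $G_1(z)$ and $G_2(z)$ be the convolution kernels of $(1-\Pi)\mathcal U(\tau)$ and $\Pi\,\mathcal U(-\tau)$. Set $D_1=z+\sigma_1\tau$ and $D_2=z-\sigma_2\tau$. We claim that
\begin{equation}\label{kernel}
|G_i(z)|\lesssim\frac1{D_i}\Big(\frac{Cn}{\delta D_i}\Big)^n\qquad\text{if }D_i>0 .
\end{equation}
By contour deformation, $G_i=\frac1\pi\re\int g_i(\zeta)\nu(\zeta)\,\dd\zeta$, where
\[
g_1(\zeta)=\int_\zeta^{\zeta+e^{i\pi/4}\infty}e^{i(z\xi+\tau\xi^3)}\dd\xi,\qquad g_2(\zeta)=-\int_\zeta^{\zeta+i\infty}e^{i(z\xi-\tau\xi^3)}\dd\xi .
\]
Indeed, the first integrand is bounded by $e^{-D_1\im\xi}$ for $0\le\im\xi\le\re\xi-\xi_1$. The second is bounded by $e^{-D_2\im\xi}$ for $\im\xi\ge0$ and $|\re\xi|\le\xi_2$.

The functions $g_i$ and $\nu$ are holomorphic. We replace $[\xi_1,\xi_2]$ by the two legs of the right isosceles triangle above it. On this contour,
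\[
|g_i|\lesssim D_i^{-1}e^{-D_i\im\zeta},\qquad|\nu|\lesssim\delta^{-1}(C\im\zeta/\delta)^n .
\]
Maximizing in $\im\zeta$ gives~\eqref{kernel}.

\textbf{Step 2.} Proof of~\eqref{iter}. Write $X=X_{\delta,R}$, $\tilde X=X_{\varrho\delta,\varrho R}$ and $s_1=R/(8L+24)$. For $t\ge s_1$, the required bound follows from~\eqref{est:future}. For $t<s_1$ and $s_0<t$, Duhamel's formula gives
\begin{align*}
(1-\Pi)u(t)&=(1-\Pi)\mathcal U(t-s_0)u(s_0)-\int_{s_0}^t(1-\Pi)\mathcal U(t-s)\partial_x(u^5)(s)\,\dd s,\\
\Pi u(t)&=\Pi\,\mathcal U(t-s_1)u(s_1)+\int_t^{s_1}\Pi\,\mathcal U(t-s)\partial_x(u^5)(s)\,\dd s .
\end{align*}
We estimate these in $L^2(x>\tilde X(t))$, splitting each function of time $s$ at the point $X(s)$.

If $x>\tilde X(t)$, $x'<X(s)$, $z=x-x'$ and $\tau=|t-s|$, then $D_i\ge R/8+\delta\tau/12$ in the respective formula. Take $n=\lfloor c\delta R\rfloor$ with $c$ small. By~\eqref{kernel} and Young's inequality, the operators acting on the parts $x'<X(s)$ have norm $O(e^{-n}(1+\delta\tau/R)^{-2})$. Since $u$ and $\partial_x(u^5)$ are bounded in $L^2$, these parts contribute $O(R\delta^{-1}e^{-n})$.

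On $x'>X(s)$, the inequality $\|u\|_{L^\infty}^2\le2\|u\|_{L^2}\|u_x\|_{L^2}$ and~\eqref{est:ext} give
\[
\|\partial_x(u^5)(s)\|_{L^2(x>X(s))}\lesssim m(\delta,R)^2(1+|s|)^{-3/2}.
\]
The corresponding part of $u(s_1)$ is $O(e^{-\epsilon_0s_1})$, and that of $u(s_0)$ tends to $0$ as $s_0\to-\infty$. This proves~\eqref{iter}.

\textbf{Step 3.} Iteration. For a large integer $N$ and $0\le j\le N$, set
\[
\delta_j=\eta\varrho^{j-N},\qquad r_j=N^2\varrho^{j+N},\qquad m_j=2C\,m(\delta_j,r_j).
\]
By~\eqref{iter}, there is $c'>0$ independent of $N$ such that
\[
m_{j+1}\le\tfrac12m_j^2+\tfrac12\exp(-c'N^2\varrho^{2j+2}).
\]
By~\eqref{est:ext}, $m(0,R)\to0$ as $R\to\infty$, so $m_0\le e^{-1}$. Since $\varrho^2<2$, induction gives $m_j\le\exp(-\min(2^j,c'N^2\varrho^{2j}))$. For $j=N$ large, we obtain $m(\eta,N^2\varrho^{2N})\lesssim\exp(-c'N^2\varrho^{2N})$. The result follows since $m$ is monotone in $R$.
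\end{proof}

\subsection{Absence of receding modes}

\begin{proposition}\label{prop:rigid}
Every term of $\mathcal T$ satisfies $\re\mu\le0$.
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1]$, and call a type \emph{good} if $\re\mu\le\eta\re\kappa$, and \emph{bad} otherwise. It suffices to prove that all terms of $\mathcal T$ are good. Products of good terms are good. In the variable $y=x+\eta t$, a good term is $e^{-\kappa y}$ times a function of at most polynomial growth for $t\le0$. Set $\omega(\kappa)=\kappa^3+\eta\kappa$. A mode is bad exactly when $\re\omega(\kappa)<0$.

Let $F_a$ be the sum of the good terms of $\mathcal T$ with $\re\kappa<a$. It is finite, because these terms satisfy $\re(\mu+L\kappa)\le(L+\eta)a$. We say that $\mathrm H(a)$ holds if, for all $a'<a$ and $\epsilon>0$, there is $C$ such that
\[
\|e^{a'y}(u-F_a)(t)\|_{L^2(y>-1)}\lesssim e^{\epsilon t_-+Ct_+}\qquad(t\in\RR).
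\]
Apply Proposition~\ref{prop:exp} with $\eta/2$ in place of $\eta$, and use the $H^1$ bound. We find $a_0>0$ such that $F_{a_0}=0$ and
\begin{equation}\label{point}
|u(t,x)|\lesssim e^{-a_0(x-\eta t_--Lt_+)}\qquad\text{for }x\ge\eta t_-+Lt_+-1 .
\end{equation}
In particular, $\mathrm H(a_0)$ holds.

\textbf{Step 1.} If $\mathrm H(a)$ holds, then all terms of $\mathcal T$ with $\re\kappa<a$ are good.

Suppose that a bad term has $\re\kappa<a'<a$. Choose $L'\ge L$ so large that
\[
\re(\mu+L'\kappa)<A:=a'(L'+\eta)-C.
\]
By $\mathrm H(a)$ and~\eqref{est:tail}, for large $K$,
\[
\|(\mathcal T^K-F_a)(t,L't+\cdot)\|_{L^2(0,1)}\lesssim e^{-At}\qquad(t\to+\infty).
\]
The function inside the norm is an exponential polynomial in $t$. Its coefficient of $e^{-(\mu+L'\kappa)t}$ is nonzero, since terms with distinct $\kappa$ are linearly independent on $(0,1)$. This contradicts the choice of $L'$.

In particular, all terms of $\mathcal T$ have $\re\kappa\ge a_0$. It remains to prove that $\mathrm H(a)$ implies $\mathrm H(b)$, where $a\ge a_0$ and $b=a+a_0$.

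\textbf{Step 2.} Equations. If a product of five terms of $\mathcal T$ has $\re\kappa<b$, then each factor has $\re\kappa<a$, and so is good. Since $\Psi(\mathcal T)=0$, this has three consequences.
\begin{itemize}
\item Every bad term of $\mathcal T$ with $\re\kappa<b$ is a mode.
\item All terms of $\Psi(F_b)$ are good and have $\re\kappa\ge b$.
\item If $K>(L+\eta)b$, all terms of $\Psi(\mathcal T^K)$ have $\re(\mu+L\kappa)\ge K$ and $\re\kappa\ge b$.
\end{itemize}
For a function $F$ and a moving cutoff $\chi=\chi(x-\beta t)$, we have
\begin{equation}\label{cut}
\begin{gathered}
(\partial_t+\partial_x^3)\big(\chi(u-F)\big)=S_0+\partial_xS_1,\\
S_0=-\chi\Psi(F)+\chi'(u^5-F^5)+(\chi'''-\beta\chi')(u-F),\\
S_1=-\chi(u^5-F^5)+3\chi'\partial_x(u-F).
\end{gathered}
\end{equation}
Set $w=\chi(y)(u-F_b)$ and $\hat w(t,\kappa)=\int e^{\kappa y}w\,\dd y$. By $\mathrm H(a)$, this transform is holomorphic for $0<\re\kappa<a$.

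\textbf{Step 3.} Continuation from the future. We claim that $\hat w(0,\cdot)$ extends meromorphically to $0<\re\kappa<b$, with poles only where $\re\omega<0$.

Let $z=x-Lt$ and $w^+=\chi(z)(u-\mathcal T^K)$, with $K$ large and $t\ge0$. By Step 1, all terms of $\mathcal T^K-F_a$ have $\re\kappa\ge a$. So $\mathrm H(a)$ gives $\|e^{a'z}w^+\|_{L^2}\lesssim e^{Ct}$ for $a'<a$, with an exponent $C$ independent of $K$. Interpolating with~\eqref{est:tail}, for any given $A$ we can choose $K$ such that
\[
\|e^{(a-a_0/2)z}w^+\|_{L^2}\lesssim e^{-At}.
\]
By~\eqref{point}, we have $|u|^4+|\mathcal T^K|^4\lesssim e^{-3a_0z}$ for $z\ge-1$. Together with Step 2 and~\eqref{est:tail}, this shows that the sources in~\eqref{cut} for $w^+$ satisfy $\|e^{b'z}S_i\|_{L^2}\lesssim e^{-At}$ for all $b'<b$.

Fix a large $\Lambda$ and take $A>\Lambda^3+L\Lambda$. For $|\kappa|<\Lambda$ and small $\re\kappa>0$, integration in time gives
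\[
\int e^{\kappa x}w^+(0,x)\,\dd x=-\int_0^\infty\!\!\int e^{\kappa x-\kappa^3t}(S_0-\kappa S_1)\,\dd x\,\dd t .
\]
The right-hand side is holomorphic in $\{|\kappa|<\Lambda,\ 0<\re\kappa<b\}$. Moreover,
\[
w(0)-w^+(0)=\chi\,(\mathcal T^K-F_b)(0).
\]
The transform of this difference is meromorphic. Its poles with $\re\kappa<b$ come from bad terms, which are modes by Step 2. Since $\Lambda$ is arbitrary, the claim follows.

\textbf{Step 4.} Continuation from the past. Let $S_0,S_1$ now be the sources in~\eqref{cut} for $w$. By $\mathrm H(a)$,~\eqref{point}, Step 2 and the $H^1$ bound, for all $b'<b$ and $\epsilon>0$,
\begin{equation}\label{source}
\|e^{b'y}S_i(t)\|_{L^2}\lesssim e^{\epsilon t_-+Ct_+}.
\end{equation}
So $\hat S=\hat S_0-\kappa\hat S_1$ is holomorphic for $0<\re\kappa<b$. We have $\partial_t\hat w=\omega\hat w+\hat S$. If $\re\omega<0$ and $\re\kappa<a$, then $\mathrm H(a)$ allows us to integrate from $-\infty$:
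\begin{equation}\label{past}
\hat w(t,\kappa)=\int_{-\infty}^te^{\omega(t-s)}\hat S(s,\kappa)\,\dd s .
\end{equation}
The right-hand side is holomorphic in
\[
\{0<\re\kappa<b,\ \re\omega<0\}=\{0<\re\kappa<b,\ 3(\im\kappa)^2>(\re\kappa)^2+\eta\}.
\]
Both components of this set meet $\{\re\kappa<a\}$. Therefore the extension in Step 3 has no poles. The formula
\begin{equation}\label{zero}
\hat w(t,\kappa)=e^{\omega t}\hat w(0,\kappa)+\int_0^te^{\omega(t-s)}\hat S(s,\kappa)\,\dd s
\end{equation}
now extends $\hat w(t,\cdot)$ holomorphically to $0<\re\kappa<b$ for every $t$. The identity~\eqref{past} remains valid there when $\re\omega<0$.

\textbf{Step 5.} Conclusion. We estimate $\hat w(t,\cdot)$ in $L^2$ on the lines $\re\kappa=b'$, locally uniformly for $b'\in(0,b)$. Let first $t\le0$.

Where $\re\omega\le-2\epsilon$, we use~\eqref{past},~\eqref{source} and
\[
(1+|\kappa|)e^{\tau\re\omega}\lesssim(1+\tau^{-1/2})e^{-3\epsilon\tau/2}\qquad(\tau>0).
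\]
This gives the bound $O(e^{\epsilon|t|})$. The rest of the line is a bounded segment, on which~\eqref{zero} gives $O(e^{3\epsilon|t|})$.

For $t\ge0$, we use~\eqref{zero} and $(1+|\kappa|)e^{\tau\re\omega}\lesssim\tau^{-1/2}e^{C\tau}$, which gives $O(e^{C't})$. By the Paley-Wiener theorem, $\mathrm H(b)$ holds.

Thus $\mathrm H(a)$ holds for all $a$. By Step 1, all terms of $\mathcal T$ are good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c_2/c_1\notin\mathcal Z$, and suppose that the conclusion fails. Then the incoming two-soliton is global and bounded in $H^1$. After the change $(t,x)\mapsto(-t,-x)$, it is the solution of Proposition~\ref{prop:tail} with positions $-x_j$; see Remark~\ref{re:signs}. By Proposition~\ref{prop:mode}, its tail contains a term with $\re\mu=-\re\kappa^3>0$. This contradicts Proposition~\ref{prop:rigid}.
\end{proof}

\end{document}
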